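\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\setlist[enumerate]{label=({\roman*})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\vp{\varphi}
\def\W{\mathcal W}
\def\V{\mathcal V}
\def\T{\mathcal T}
\def\PG{P_{\mathrm G}}
\def\one{\mathbf 1}
\def\pt{\mathrm{pt}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The range of Gurevi\v{c} pressure and spectral radius]
{The range of Gurevi\v{c} pressure and spectral radius over the quotients of a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

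\begin{abstract}
We show that the Gurevi\v{c} pressures of the intermediate extensions of a symmetric skew
product over a BIP shift fill an interval, whenever the group virtually embeds in a right-angled
Artin group. We also show that every number in $[\sqrt{2k-1}/k,1]$ is the spectral radius of the
simple random walk on a $k$-generator group, and we determine the critical exponents of normal
subgroups, and the bottoms of the spectra of regular covers, for closed hyperbolic surfaces and
$3$-manifolds. All of these results come from one chain of normal subgroups, along which the norm
of every positive convolution operator varies continuously.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma:\Sigma\to\Sigma$ be a countable state Markov shift and let $\vp:\Sigma\to\R$ be a
suitably regular potential. A function $\psi$ from $\Sigma$ to a countable group $\Gamma$ defines
a skew product
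\[
T_\psi:\Sigma\times\Gamma\to\Sigma\times\Gamma,\qquad T_\psi(x,g)=(\sigma x,g\psi(x)),
\]
whose Gurevi\v{c} pressure $\PG(\vp,T_\psi)$ is the exponential growth rate of a weighted count of
periodic points. Each normal subgroup $N$ of $\Gamma$ gives an intermediate extension, defined by
$\psi_N=\psi \bmod N$, and
\begin{equation}\label{eq:range}
\PG(\vp,T_\psi)\le \PG(\vp,T_{\psi_N})\le \PG(\vp,\sigma).
\end{equation}
The top of this range is well understood. For symmetric extensions of shifts with the
\emph{big images and pre-images} (BIP) property, Stadlbauer \cite{Stadlbauer} showed that the
second inequality is an equality exactly when $\Gamma/N$ is amenable. Without symmetry, an
amenable extension has the same pressure as its abelianization. This is due to Dougall and Sharp
\cite{DougallSharp} for subshifts of finite type and to Sharp \cite{Sharp} for countable state
shifts. These results leave open which values occur when $\Gamma/N$ is \emph{not} amenable.

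Our first result says that, for a large class of groups, all values occur. Let $\V$ be the class
of groups with a finite index subgroup that embeds in a finitely generated right-angled Artin
group. It contains finitely generated free groups, surface groups, the fundamental groups of closed
hyperbolic $3$-manifolds and, more generally, all hyperbolic groups acting properly and cocompactly
on a CAT(0) cube complex \cite{Agol}, \cite{HaglundWise}. The remaining terms in the statement are
defined in section \ref{sec:shifts}.

\begin{theorem}\label{th:pressure}
Suppose that
\begin{itemize}
\item $\sigma:\Sigma\to\Sigma$ is a countable state Markov shift satisfying BIP,
\item $\vp:\Sigma\to\R$ is locally H\"older continuous and summable,
\item $\Gamma$ is a finitely generated group in $\V$, and
\item $T_\psi:\Sigma\times\Gamma\to\Sigma\times\Gamma$ is transitive and symmetric.
\end{itemize}
Then
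\[
\{\PG(\vp,T_{\psi_N}) : N\lhd\Gamma\}=[\PG(\vp,T_\psi),\PG(\vp,\sigma)].
\]
\end{theorem}

The same question arises for the older invariants on which (\ref{eq:range}) is modelled. Kesten
\cite{Kesten1}, \cite{Kesten2} proved that the spectral radius of the simple random walk on a group
with $k\ge2$ generators lies in $[\sqrt{2k-1}/k,1]$, the endpoints corresponding to free and to
amenable groups. Grigorchuk \cite{Grigorchuk} and Cohen \cite{Cohen} gave a version for the growth
rates of normal subgroups of free groups, and Brooks \cite{Brooks} gave one for the Laplacian on
regular covers. (See \cite{GH} for a survey.) Both ends of Kesten's interval are known to be
accumulation points of spectral radii \cite{Ollivier}, \cite{Osin}, and Kassabov and Pak \cite{KP}
showed that continuum many values occur with a fixed number of generators. To our knowledge, the
set of values was not known to be dense, or to contain any interval. More is known if one drops
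normality: Coulon, Louvaris, Wise and Yehuda \cite{CLWY} showed that the growth rates of arbitrary
subgroups of a free group or a surface group of growth rate $\delta$ fill $[0,\delta]$. For a
general hyperbolic group, they obtain an interval containing $[0,\delta/2]$.

\begin{theorem}\label{th:classical}
\leavevmode
\begin{enumerate}
\item Let $k\ge2$. Every number in $[\sqrt{2k-1}/k,1]$ is the spectral radius of the simple random
walk on a group with $k$ generators, and every number in $[0,2k-2]$ is the Cheeger constant of the
Cayley graph of such a group. The groups may be taken to be residually finite and of arbitrarily
large girth.
\item Let $\Gamma\in\V$ be a non-elementary hyperbolic group, acting properly and cocompactly by
isometries on a proper geodesic space, with critical exponent $\delta$. Then the critical exponents
of the infinite normal subgroups of $\Gamma$ form the interval $(\delta/2,\delta]$.
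\item Let $M$ be a closed connected Riemannian manifold with $\pi_1(M)\in\V$ and universal cover
$\widetilde M$. Then the bottoms of the spectra of the regular covers of $M$ form the interval
$[0,\lambda_0(\widetilde M)]$. This is $[0,1/4]$ for every closed hyperbolic surface and $[0,1]$
for every closed hyperbolic $3$-manifold.
\end{enumerate}
\end{theorem}

Both theorems follow from the next one, which is the main result of the paper. For $N\lhd\Gamma$
and a non-negative $f\in\ell^1(\Gamma)$, let $\|f\|_N$ be the norm of the operator
$u\mapsto\sum_g f(g)u(\,\cdot\,g)$ on $\ell^2(\Gamma/N)$.

\begin{theorem}\label{th:chain}
Let $\Gamma$ be a finitely generated group in $\V$. There is an increasing family
$(N_t)_{0\le t\le1}$ of normal subgroups, with $N_0=\{e\}$, $N_1=\Gamma$ and each $\Gamma/N_t$
residually finite, such that
\[
t\mapsto\|f\|_{N_t\cap K}
\]
is continuous and non-decreasing for every non-negative $f\in\ell^1(\Gamma)$ and every
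$K\lhd\Gamma$.
\end{theorem}

\begin{remarks}
(i) Some hypothesis on $\Gamma$ is necessary. If $\Gamma$ is infinite and has property (T), then
the spectral radii of its infinite quotients are bounded away from $1$, while its finite quotients
give the value $1$.

\noindent
(ii) Symmetry cannot be dropped from Theorem \ref{th:pressure}: a walk on $\Z$ with non-zero drift
gives exactly two values. In view of \cite{Sharp}, the natural statement without symmetry would
have the pressure of the abelianized extension as its upper endpoint. We do not know whether it
holds.

\noindent
(iii) Combining Theorem \ref{th:classical}(ii) with \cite{CLWY}, the growth rates of all subgroups
fill $[0,\delta]$ for every non-elementary hyperbolic group in $\V$.
\end{remarks}

The idea of the proof is as follows. If $\Gamma/K$ carries an almost invariant probability measure,
then replacing $N$ by $N\cap K$ changes $\|f\|_N$ very little, whatever $N$ is. So we look for
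finitely many such $K$ whose intersection gives a quotient that is spectrally close to $\Gamma$
itself. For a free group, we use one $K$ for each reduced word of length $n$. The word is turned
into a power $a^n$ in one of the $n+1$ coordinates of a wreath product, and each coordinate may
move within a window of width $n$ without detecting non-amenability. Confining a coordinate costs
$O(n^{-2})$, so each $K$ costs only $O(n^{-1})$. On the other hand, no long reduced word stays
inside all of the windows.

Several ingredients come from elsewhere. Intersections of normal subgroups were used to vary the
spectral radius in \cite{KP}, and intermediate value arguments were used for finite graphs and
finite covers by Alon and Wei \cite{AlonWei} and Magee \cite{Magee}. Our window groups are variants
of the virtually free groups in \cite{OOS} and are related to Osin's examples \cite{Osin}. The
finite actions we use go back to M.~Hall \cite{Hall}. The passage to right-angled Artin groups
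uses products of trees as in \cite{DJ}, and is close in spirit to the work of Magee and Thomas
\cite{MageeThomas}.

The paper is organized as follows. Section \ref{sec:shifts} contains the dynamical definitions.
Sections \ref{sec:defect} and \ref{sec:trees} introduce a way of comparing quotients and estimate
it using trees. The main construction is in section \ref{sec:frag}, and section \ref{sec:chain}
deduces Theorem \ref{th:chain} and Theorem \ref{th:classical}(i). Theorem \ref{th:pressure} is
proved in section \ref{sec:pressure} and the rest of Theorem \ref{th:classical} in section
\ref{sec:geometry}.

\section{Markov shifts and skew products}\label{sec:shifts}

Consider a directed graph on a countable set of states. Let $\Sigma$ be the set of infinite paths
$x=(x_1,x_2,\ldots)$ and let $\sigma$ be the shift. We call $\sigma$ \emph{transitive} if any two
states (possibly equal) are joined by a path of positive length. It satisfies \emph{BIP} if there
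is a finite set $\mathcal B$ of states such that every state has a predecessor and a successor in
$\mathcal B$. We write $\W_n$ for the set of allowed words with $n$ letters and $[w]$ for the
cylinder of $w$.

A function $\vp:\Sigma\to\R$ is \emph{locally H\"older continuous} if its oscillation on each
$[w]$, $w\in\W_n$, is at most $C\theta^n$, for some $C>0$ and $0<\theta<1$ and all $n\ge1$. Put
$\vp^n=\sum_{j<n}\vp\circ\sigma^j$ and $\vp_+(w)=\sup_{[w]}\vp^n$ for $w\in\W_n$. Then there is
$B>0$ such that
\begin{equation}\label{eq:distortion}
\vp^n(x)\ge\vp_+(w)-B\qquad\text{for all }n\ge1,\ w\in\W_n,\ x\in[w].
\end{equation}
We say that $\vp$ is \emph{summable} if $\sum_{w\in\W_1}e^{\vp_+(w)}<\infty$.

We always assume that $\psi(x)=\psi(x_1)$, and we write $\psi(w)=\psi(w_1)\cdots\psi(w_n)$. The
skew product $T_\psi$ is the Markov shift with an edge from $(i,g)$ to $(j,g\psi(i))$ for each edge
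from $i$ to $j$. If it is transitive then so is every $T_{\psi_N}$. Fix a state $z$ and set
\[
Z_n(N)=\sum_{\substack{\sigma^nx=x,\ x_1=z\\ \psi(x_1\cdots x_n)\in N}}e^{\vp^n(x)},
\qquad
\PG(\vp,T_{\psi_N})=\limsup_{n\to\infty}\frac1n\log Z_n(N).
\]
This is the \emph{Gurevi\v{c} pressure}, and it does not depend on $z$ \cite{Sarig}. For
$N=\Gamma$ it is $\PG(\vp,\sigma)$. Finally, let
\begin{equation}\label{eq:fn}
f_n(g)=\sum_{w\in\W_n,\ \psi(w)=g}e^{\vp_+(w)}.
\end{equation}
We call the extension \emph{symmetric} (for $\vp$) if $f_n(g^{-1})\le D_nf_n(g)$ for all $g$ and
$n$, where $D_n^{1/n}\to1$. This holds, for example, if there is an involution of the states which
reverses edges, inverts $\psi$ and, acting on $\W_n$ by reversal, changes $\vp_+$ by $o(n)$
uniformly (cf.\ \cite{Stadlbauer}, \cite{Jaerisch}).

\section{Convolution operators and almost equivariant maps}\label{sec:defect}

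For non-negative $f\in\ell^1(\Gamma)$, write $f(N)=\sum_{g\in N}f(g)$ and $\check f(g)=f(g^{-1})$.
The norm $\|f\|_N$ is monotone in $f$ and submultiplicative under convolution, and
\begin{equation}\label{eq:kesten}
f(N)\le\|f\|_N\le\|f\|_1,\qquad
\|f\|_N^2=\lim_{k\to\infty}(f*\check f)^{*k}(N)^{1/k}
\end{equation}
(see \cite{Kesten1}). If $f$ is a symmetric probability measure, $\|f\|_N$ is the spectral radius
of the induced random walk on $\Gamma/N$.

All $\Gamma$-sets below are non-empty and countable, with $\Gamma$ acting on the right. The action
extends to functions by $(us)(xs)=u(x)$. For $\Gamma$-sets $X,Y$ and a finite set
$S\subset\Gamma$, define
\[
\Delta_S(X,Y)=\inf_{p:Y\to\Prob(X)}\ \sup_{y\in Y,\ s\in S}\|p(ys)-p(y)s\|_1 .
\]
Thus, if $\pt$ is the one point set, $\Delta_S(X,\pt)$ is small when $X$ carries an almost
invariant probability measure. If the supremum for a given $p$ is $\epsilon$, then the linear
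extension $p:\ell^1(Y)\to\ell^1(X)$ is a contraction and
\begin{equation}\label{eq:linear}
\|p(us)-p(u)s\|_1\le\epsilon\|u\|_1\qquad(u\in\ell^1(Y),\ s\in S).
\end{equation}

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item If there is an equivariant map $Y\to X$ then $\Delta_S(X,Y)=0$.
\item $\Delta_S(X,Z)\le\Delta_S(X,Y)+\Delta_S(Y,Z)$.
\item $\Delta_S(X\times Z,Y\times Z)\le\Delta_S(X,Y)$.
\item If each element of $S'$ is a product of at most $L$ elements of $S\cup S^{-1}$ then
$\Delta_{S'}(X,Y)\le L\Delta_S(X,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use point masses. For (ii), compose the two maps and use (\ref{eq:linear}). For (iii), use
$(y,z)\mapsto p(y)\otimes\one_{\{z\}}$. For (iv), telescope, noting that
$\|p(ys^{-1})-p(y)s^{-1}\|_1=\|p(ys^{-1})s-p(y)\|_1$.
\end{proof}

Call two $\Gamma$-sets \emph{equivalent} if there are equivariant maps between them in both
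directions. By (i) and (ii), $\Delta_S$ depends only on equivalence classes. A homomorphism
$\alpha:\Gamma\to A$ makes $A$ into a $\Gamma$-set by right multiplication. Each orbit is a copy of
$\Gamma/\ker\alpha$, so $A$ is equivalent to $\Gamma/\ker\alpha$. In particular,
$\Gamma/N\times\Gamma/K$ is equivalent to $\Gamma/(N\cap K)$.

\begin{lemma}\label{lem:lift}
If $N,N'\lhd\Gamma$ and $f\ge0$ is supported on $S$, then
\[
\|f\|_N\ge\bigl(1-\tfrac12\Delta_S(\Gamma/N,\Gamma/N')\bigr)\|f\|_{N'}.
\]
In particular, $\|f\|_N\ge\|f\|_{N'}$ if $N'\subset N$.
\end{lemma}

\begin{proof}
Take $p:\Gamma/N'\to\Prob(\Gamma/N)$ with supremum $\epsilon$. For non-negative
$u\in\ell^2(\Gamma/N')$ put $\tilde u=p(u^2)^{1/2}$, so that $\|\tilde u\|_2=\|u\|_2$. For
non-negative $u,v$ and $s\in S$, the Cauchy--Schwarz inequality gives
\[
\sum_x\tilde u(x)\tilde v(xs)\ge\sum_yu(y)v(ys)\sum_x\sqrt{p(y)(x)\,p(ys)(xs)} .
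\]
The inner sum is at least $\sum_x\min\{p(y)(x),p(ys)(xs)\}\ge1-\epsilon/2$. Multiply by $f(s)$,
sum over $s$ and take the supremum over non-negative unit vectors $u$ and $v$. The last statement
follows from Lemma \ref{lem:basic}(i).
\end{proof}

\section{Actions on trees}\label{sec:trees}

A quotient of $\Gamma$ that agrees with $\Gamma$ on a large ball need not be spectrally close to
it, as finite quotients show. The next lemma gives a sufficient condition. It is a form of the
standard argument that trees have asymptotic dimension one.

\begin{lemma}\label{lem:trees}
Let $\Gamma$ be generated by a finite set $S$, with word length $|\cdot|$, and let
$\alpha:\Gamma\to A$ be a homomorphism. Let $r,R\ge1$ be integers and let $\pi_1,\ldots,\pi_m$ be
maps from $A$ to the vertex sets of trees. Suppose that
\begin{enumerate}
\item $d(\pi_i(x),\pi_i(xs))\le1$ for all $i$, all $x\in A$ and all $s\in S$;
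\item $\sum_id(\pi_i(x),\pi_i(xg))>2mr$ for all $x\in A$ and all $g\in\Gamma$ with $|g|=R$;
\item $\alpha$ is injective on $\{g:|g|\le R\}$.
\end{enumerate}
Then $\Delta_S(\Gamma,A)\le2m/r$.
\end{lemma}

\begin{proof}
Choose a root in each tree, and choose $j_1,\ldots,j_m$ independently and uniformly in $\Z/r\Z$.
In the $i$th tree, delete every edge whose distance from the root is congruent to $j_i$. Each edge
is deleted with probability $1/r$, and each remaining component has diameter less than $2r$.

For $x\in A$ and $s\in S$, join $x$ to $xs$ by an edge labelled $s$ if, for every $i$, the vertices
$\pi_i(x)$ and $\pi_i(xs)$ lie in the same component. By (i), each such edge is absent with
probability at most $m/r$. Pick a base point $x_0$ in each connected component of the resulting
graph on $A$. A path from $x_0$ has a label $g\in\Gamma$, namely the product of its edge labels,
inverted when an edge is traversed backwards. It ends at $x_0g$, and
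$\sum_id(\pi_i(x_0),\pi_i(x_0g))\le2mr$. Hence $|g|\ne R$ by (ii). The same applies to all initial
segments of the path, so $|g|<R$. By (iii), $g$ depends only on the endpoint $x$, and we call it
$\kappa(x)$.

Whenever the edge labelled $s$ from $x$ is present, we have $\kappa(xs)=\kappa(x)s$. Letting $p(x)$
be the law of $\kappa(x)$, we obtain $\|p(xs)-p(x)s\|_1\le2m/r$.
\end{proof}

Our trees come from HNN extensions; see \cite{Serre} for background. For a finitely generated group
$V$ and $c\ge1$, let $V(c)$ be the intersection of the kernels of all homomorphisms from $V$ to the
symmetric group $\Sym(c)$. Then $V_c=V/V(c)$ is finite, $V(c)$ decreases with $c$, and any
homomorphism $V\to V'$ maps $V(c)$ into $V'(c)$.

Suppose that $V$ is residually finite, that $U$ and $U'$ are retracts of $V$, and that
$\tau:U\to U'$ is an isomorphism. Let
\[
E=\langle V,a\mid aua^{-1}=\tau(u),\ u\in U\rangle .
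\]
Using the inclusions and the retractions, we see that $U\cap V(c)=U(c)$ and $U'\cap V(c)=U'(c)$. So
$\tau$ induces an isomorphism between the images of $U$ and $U'$ in $V_c$. The corresponding HNN
extension $E_c$ of $V_c$ is a quotient of $E$, and it is virtually free because $V_c$ is finite.

The Bass--Serre tree $\T$ of $E$ has vertex set $E/V$, with $gV$ adjacent to $gaV$. Put
$\ell(g)=d(V,gV)$. This is the number of letters $a^{\pm1}$ in any expression
$g=v_0a^{\pm1}v_1\cdots a^{\pm1}v_q$, $v_i\in V$, that has no \emph{pinch}, i.e.\ no subword
$ava^{-1}$ with $v\in U$ or $a^{-1}va$ with $v\in U'$. Define $\T_c$ and $\ell_c$ in the same way
for $E_c$.

\begin{lemma}\label{lem:hnn}
Let $g\in E\setminus\{e\}$. For all sufficiently large $c$, the image of $g$ in $E_c$ is
non-trivial and $\ell_c(g)=\ell(g)$.
\end{lemma}

\begin{proof}
Let $\varrho:V\to U$ be a retraction. If $v\in UV(c)$ then $v^{-1}\varrho(v)\in V(c)$. If
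$v\notin U$ then $v^{-1}\varrho(v)\ne e$, so residual finiteness gives $v\notin UV(c)$ for all
large $c$. The same holds for $U'$. Hence an expression for $g$ with no pinch still has none in
$E_c$, and $\ell_c(g)=\ell(g)$. This gives non-triviality unless $g\in V$, in which case $g$
survives in $V_c\subset E_c$ for large $c$.
\end{proof}

\section{Fragmentation}\label{sec:frag}

Call a countable group $\Gamma$ \emph{fragmentable} if, for every finite $S\subset\Gamma$ and every
$\epsilon>0$, there are finitely many homomorphisms $\alpha_i:\Gamma\to A_i$, with $A_i\in\V$, such
that
\begin{equation}\label{eq:frag}
\Delta_S(A_i,\pt)\le\epsilon\ \text{ for all }i
\qquad\text{and}\qquad
\Delta_S\Bigl(\Gamma,\prod_iA_i\Bigr)\le\epsilon .
\end{equation}
By Lemma \ref{lem:basic}(iv), if $\Gamma$ is finitely generated then it suffices to check this for
one finite generating set. In this section we prove the following.

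\begin{proposition}\label{prop:frag}
Every group in $\V$ is fragmentable.
\end{proposition}

Let $\Omega$ be a finite set, on which $\Sym(\Omega)$ acts on the right. The wreath product
$H\wr\Sym(\Omega)$ is $H^\Omega\times\Sym(\Omega)$ with multiplication
\begin{equation}\label{eq:wreath}
((x_\omega),q)\,((h_\omega),q')=((x_\omega h_{\omega q}),qq').
\end{equation}
Recall that a group containing $H$ as a subgroup of index $n$ embeds in $H\wr\Sym(n)$. The class
$\V$ is closed under taking subgroups, finite direct products and finite index overgroups, and
hence under $H\mapsto H\wr\Sym(\Omega)$. Its members are residually finite, since right-angled
Artin groups are linear \cite{HsuWise}.

\begin{lemma}\label{lem:permanence}
\leavevmode
\begin{enumerate}
\item Subgroups of fragmentable groups are fragmentable.
\item If $H$ is fragmentable then so is $H\wr\Sym(\Omega)$.
\item Suppose that, for every finite $S\subset\Gamma$ and $\epsilon>0$, there is a homomorphism
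from $\Gamma$ to a fragmentable group $H$ with $\Delta_S(\Gamma,H)\le\epsilon$. Then $\Gamma$ is
fragmentable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), restrict the $\alpha_i$ to the subgroup $\Gamma'$ and note that $\Gamma$ and $\Gamma'$ are
equivalent $\Gamma'$-sets. For (iii), compose the homomorphisms and use Lemma \ref{lem:basic}(ii).

For (ii), let $S'$ be a finite subset of the wreath product and let $S\subset H$ be the set of all
coordinates of its elements. If $X$ is an $H$-set, then (\ref{eq:wreath}) defines an action of the
wreath product on $X^\wr=X^\Omega\times\Sym(\Omega)$. Given $p:Y\to\Prob(X)$, the map
$((y_\omega),q)\mapsto\bigotimes_\omega p(y_\omega)\otimes\one_{\{q\}}$ shows that
\[
\Delta_{S'}(X^\wr,Y^\wr)\le|\Omega|\,\Delta_S(X,Y).
\]
Take $\alpha_i:H\to A_i$ as in (\ref{eq:frag}) and consider the induced homomorphisms to
$A_i^\wr=A_i\wr\Sym(\Omega)$. The finite set $\pt^\wr$ has an invariant probability measure, so
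$\Delta_{S'}(A_i^\wr,\pt)\le|\Omega|\epsilon$. The homomorphisms to $\prod A_i^\wr$ and to
$(\prod A_i)^\wr$ have the same kernel, so $\Delta_{S'}(H^\wr,\prod A_i^\wr)\le|\Omega|\epsilon$.
\end{proof}

We now come to the main construction. Let $F$ be the free group with basis $S$, where $|S|=2$. Fix
$n\ge2$, put $\Omega=\{0,1,\ldots,n\}$ and $J=n+2$, and let $E$ be the free group on
$a,b_1,\ldots,b_J$.

The elements $b_{j,i}=a^ib_ja^{-i}$, $i\in\Z$, freely generate a subgroup of $E$. Let
\[
V=\langle b_{j,i}:0\le i\le n-1\rangle,\quad
U=\langle b_{j,i}:0\le i\le n-2\rangle,\quad
U'=\langle b_{j,i}:1\le i\le n-1\rangle ,
\]
where $j$ takes all values. Then $U$ and $U'=aUa^{-1}$ are free factors of $V$, and $E$ is the HNN
extension of $V$ with stable letter $a$ and $\tau(b_{j,i})=b_{j,i+1}$. So the notation of section
\ref{sec:trees} applies.

\begin{lemma}\label{lem:count}
If $v$ is a reduced word in $a,b_1,\ldots,b_J$, then $\ell(v)$ is at least the number of (possibly
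overlapping) occurrences of $a^n$ in $v$.
\end{lemma}

\begin{proof}
As $g$ runs through the prefixes of $v$, the vertices $gV$ trace a path in $\T$ from $V$ to $vV$.
The letters $b_j^{\pm1}$ leave it stationary. A letter $a^{\pm1}$ connects two prefixes $g$ and
$ga$, in some order, and crosses the edge joining $gV$ to $gaV$. The exponent sum of $a$ is constant
on cosets of $V$. So two such letters, associated to distinct prefixes $g$ and $g'$, cross the same
edge only if $gV=g'V$ and $gaV=g'aV$, that is, only if $g^{-1}g'\in V\cap aVa^{-1}=U'$. The reduced
word of a non-trivial element of $U'$ begins with $a^ib_j^{\pm1}$, for some $1\le i\le n-1$, and
ends with $a^{-1}$.

Suppose that the prefix $g$ is followed in $v$ by $a^n$. If $g'$ is a longer prefix, then
$g^{-1}g'$ is a positive power of $a$ or begins with $a^n$, so it is not in $U'$. If $g'$ is a
shorter prefix, then $(g')^{-1}g$ does not end with $a^{-1}$, because $v$ is reduced, so it is not
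in $U'$ either. Thus the edge from $gV$ to $gaV$ is crossed exactly once, and so it lies on the
geodesic from $V$ to $vV$. Different occurrences of $a^n$ give different edges.
\end{proof}

Let $w=w_1\cdots w_n$ be a reduced word of length $n$ in $F$. Because $w$ is reduced, the rules
$(i-1)\cdot w_i=i$, $1\le i\le n$, define a partial injection of $\Omega$ for each $s\in S$. Extend
these to permutations, obtaining a homomorphism $q_w:F\to\Sym(\Omega)$. Its Schreier graph has
$2(n+1)$ edges, of which $n$ form the path from $0$ to $n$ that spells $w$. Label each edge of this
path by $a$, in the direction from $i-1$ to $i$. Label the other $J$ edges by $b_1,\ldots,b_J$,
using each label once. Reversing an edge inverts its label.

For $g\in F$, let $\phi_{w,\omega}(g)\in E$ be the product of the labels along the path that starts
at $\omega$ and spells $g$. Then $g\mapsto((\phi_{w,\omega}(g))_\omega,q_w(g))$ is a homomorphism
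from $F$ to $E\wr\Sym(\Omega)$. Passing to the quotient $E_c$, we obtain
\[
\alpha_w:F\to A_w:=E_c\wr\Sym(\Omega),
\]
and $A_w\in\V$. The next two lemmas verify the two halves of (\ref{eq:frag}).

\begin{lemma}\label{lem:folner}
For all $c$ and all $w$, we have $\Delta_S(A_w,\pt)\le2\pi/\sqrt{n+1}$.
\end{lemma}

\begin{proof}
The finite sets $V_ca^i\subset E_c$ are disjoint. Define a unit vector in $\ell^2(E_c)$ by
\[
\xi=\Bigl(\frac{2}{(n+1)|V_c|}\Bigr)^{1/2}\ \sum_{i=0}^{n-1}
\sin\Bigl(\frac{\pi(i+1)}{n+1}\Bigr)\one_{V_ca^i}.
\]
For $0\le i\le n-1$ we have $a^ib_j=b_{j,i}a^i$ with $b_{j,i}\in V$, so $\xi b_j=\xi$. Right
multiplication by $a$ shifts $i$ by one, so $\langle\xi,\xi a^{\pm1}\rangle=\cos(\pi/(n+1))$.

Now let $\Xi((x_\omega),q)=((n+1)!)^{-1/2}\prod_\omega\xi(x_\omega)$, a unit vector in
$\ell^2(A_w)$. For $s\in S$, each $\phi_{w,\omega}(s)$ is a single letter, and therefore
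\[
\langle\Xi,\Xi s\rangle=\prod_{\omega\in\Omega}\langle\xi,\xi\,\phi_{w,\omega}(s)\rangle
\ge\cos^{n+1}\Bigl(\frac{\pi}{n+1}\Bigr)\ge1-\frac{\pi^2}{2(n+1)} .
\]
Hence the probability measure $\Xi^2$ satisfies
$\|\Xi^2-\Xi^2s\|_1\le2\|\Xi-\Xi s\|_2\le2\pi/\sqrt{n+1}$.
\end{proof}

\begin{lemma}\label{lem:together}
For fixed $n$, we have $\Delta_S(F,\prod_wA_w)\to0$ as $c\to\infty$, where the product is over all
reduced words of length $n$.
\end{lemma}

\begin{proof}
In each labelled Schreier graph, the oriented edges leaving a vertex have distinct labels. So if
$g\in F$ is a reduced word, the labels along the path defining $\phi_{w,\omega}(g)$ form a reduced
word of the same length. In particular, $\phi_{w,\omega}(g)\ne e$ if $g\ne e$.

Suppose that $w$ occurs in $g$ immediately after the prefix $g_0$, and let $\omega$ be the point
that $q_w(g_0)$ sends to $0$. Then $\phi_{w,\omega}(g)$ has an occurrence of $a^n$ in the same
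position. Every subword of $g$ of length $n$ is one of the words $w$, so Lemma \ref{lem:count} gives
\begin{equation}\label{eq:proper}
\sum_{w,\omega}\ell(\phi_{w,\omega}(g))\ge|g|-n+1 .
\end{equation}

Let $m$ be the number of pairs $(w,\omega)$; it does not depend on $c$. Given $r\ge1$, put
$R=2mr+n$. Take $c$ so large that Lemma \ref{lem:hnn} applies to all of the elements
$\phi_{w,\omega}(g)$ with $1\le|g|\le2R$. For $x\in\prod_wA_w$, let $x_{w,\omega}\in E_c$ denote its
coordinates, and put $\pi_{w,\omega}(x)=x_{w,\omega}V_c\in\T_c$. We check the hypotheses of Lemma
\ref{lem:trees}. Hypothesis (i) holds because each $\phi_{w,\omega}(s)$ is a single letter. By
(\ref{eq:wreath}),
\[
\sum_{w,\omega}d(\pi_{w,\omega}(x),\pi_{w,\omega}(xg))=\sum_{w,\omega}\ell_c(\phi_{w,\omega}(g)),
\]
so (ii) follows from (\ref{eq:proper}). Hypothesis (iii) holds by the choice of $c$. Thus
$\Delta_S(F,\prod_wA_w)\le2m/r$ for all large $c$, and $r$ is arbitrary.
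\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frag}]
Choosing first $n$ and then $c$, Lemmas \ref{lem:folner} and \ref{lem:together} show that $F$ is
fragmentable. A finite product of finitely generated virtually free groups has a finite index
subgroup which embeds in some $F^m$, and so it embeds in $(F\wr\Sym(m))\wr\Sym(m')$ for some $m'$.
By Lemma \ref{lem:permanence}, it is fragmentable.

Next let $\Gamma$ be a right-angled Artin group with standard generating set $S$, $|S|=m$. For each
$s\in S$, it is an HNN extension with stable letter $s$ and base $V^s=\langle S\setminus\{s\}\rangle$.
Here $U=U'$ is the retract of $V^s$ generated by the generators that commute with $s$, and $\tau$ is
the identity. Write $\ell^s$ and $E_c^s$ for the corresponding objects of section \ref{sec:trees}.
A shortest word for $g\in\Gamma$ has no pinch, since otherwise two letters could be deleted. So
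$\ell^s(g)$ is the number of letters $s^{\pm1}$ in this word, and $\sum_s\ell^s(g)=|g|$.

Given $r$, put $R=2mr+1$, and take $c$ so large that Lemma \ref{lem:hnn} applies, for every $s$, to
all $g$ with $1\le|g|\le2R$. Lemma \ref{lem:trees}, with $\pi_s(x)=x_sV_c^s$, gives
$\Delta_S(\Gamma,\prod_sE_c^s)\le2m/r$. The groups $E_c^s$ are virtually free, so $\Gamma$ is
fragmentable by Lemma \ref{lem:permanence}(iii).

Finally, every group in $\V$ embeds in the wreath product of a right-angled Artin group with a
finite symmetric group, and we apply parts (i) and (ii) of Lemma \ref{lem:permanence}.
\end{proof}

\section{Fragmentation implies continuity}\label{sec:chain}

Let $\Gamma\in\V$ be generated by a finite set $S$. For normal subgroups $N$ and $N'$, we abbreviate
$\Delta_S(\Gamma/N,\Gamma/N')$ to $\Delta(N,N')$. By Lemma \ref{lem:basic}, this quantity satisfies
the triangle inequality, does not increase if $N$ is enlarged or $N'$ is shrunk, and satisfies
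\begin{equation}\label{eq:intersect}
\Delta(N\cap K,N'\cap K)\le\Delta(N,N')\qquad\text{for all }K\lhd\Gamma.
\end{equation}
Let $\mathcal N=\{N\lhd\Gamma:\Gamma/N\in\V\}$. This family contains $\{e\}$ and $\Gamma$ and is
closed under finite intersections.

\begin{lemma}\label{lem:subdivide}
Let $N\subset N'$ belong to $\mathcal N$ and let $\epsilon>0$. There is a finite increasing sequence
in $\mathcal N$, from $N$ to $N'$, in which each consecutive pair $H\subset H'$ satisfies
$\Delta(H,H')\le\epsilon$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:frag} to $\Gamma/N$ and pull the kernels of the $\alpha_i$ back to
$\Gamma$. We obtain $K_1,\ldots,K_m\in\mathcal N$, all containing $N$, with
\[
\Delta(K_i,\Gamma)\le\epsilon\qquad\text{and}\qquad\Delta(N,K_1\cap\cdots\cap K_m)\le\epsilon .
\]
Put $H_0=N'$ and $H_i=H_{i-1}\cap K_i$, so that $N\subset H_m\subset\cdots\subset H_0$. Then
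$\Delta(H_i,H_{i-1})\le\Delta(K_i,\Gamma)\le\epsilon$ by (\ref{eq:intersect}), and
$\Delta(N,H_m)\le\epsilon$ because $H_m\subset K_1\cap\cdots\cap K_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chain}]
Start with $I_0=\{0,1\}$, $N_0=\{e\}$ and $N_1=\Gamma$, and apply Lemma \ref{lem:subdivide}
repeatedly to consecutive pairs. This gives finite sets $I_0\subset I_1\subset\cdots\subset[0,1]$
and an increasing family $N_t\in\mathcal N$, indexed by $t\in I=\bigcup_jI_j$, such that
$\Delta(N_t,N_{t'})\le1/j$ whenever $t<t'$ are consecutive points of $I_j$. Extend the family to
$[0,1]$ by
\[
N_t=\bigcap_{t'\in I,\ t'\ge t}N_{t'} .
\]
It is still increasing, and $\Gamma/N_t$ is residually finite because it embeds in a product of
residually finite groups.

If $t\le t'$ and $t'-t$ is less than the smallest gap in $I_j$, then $[t,t']$ is covered by at most
two consecutive intervals of $I_j$. The properties of $\Delta$ listed above then give
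\begin{equation}\label{eq:modulus}
\Delta(N_t\cap K,N_{t'}\cap K)\le2/j\qquad\text{for all }K\lhd\Gamma.
\end{equation}
If $f\ge0$ is supported on elements of length at most $L$, Lemmas \ref{lem:basic}(iv) and
\ref{lem:lift} yield
\[
(1-L/j)\|f\|_{N_{t'}\cap K}\le\|f\|_{N_t\cap K}\le\|f\|_{N_{t'}\cap K}.
\]
This proves the theorem for finitely supported $f$. The general case follows because, by
(\ref{eq:kesten}), truncating $f$ approximates $\|f\|_N$ uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:classical}(i)]
Let $\Gamma$ be free with basis $S$, $|S|=k$, and let $\mu$ be the uniform probability measure on
$S\cup S^{-1}$. Choose a normal subgroup $K$ of finite index with no non-trivial elements below a
given length. The groups $G_t=\Gamma/(N_t\cap K)$ are residually finite and have correspondingly
large girth. Their spectral radii $\|\mu\|_{N_t\cap K}$ vary continuously from $\sqrt{2k-1}/k$ at
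$t=0$ to $1$ at $t=1$, and so take every intermediate value.

The Cheeger constant of a quotient $G$ of $\Gamma$ is
\[
h(G)=\inf_{\substack{Y\subset G\\ 0<|Y|<\infty}}\frac{\sum_{s\in S}|Y\triangle Ys|}{|Y|}
=\inf_{\substack{u\in\ell^1(G)\\ u\ge0,\ u\ne0}}\frac{\sum_{s\in S}\|u-us\|_1}{\|u\|_1},
\]
where the second equality comes from decomposing $u$ into level sets. Using $p(u)$ as a test
function and applying (\ref{eq:linear}), we get $h(\Gamma/N)\le h(\Gamma/N')+k\Delta(N,N')$ for all
$N,N'\lhd\Gamma$. For $t\le t'$ we have $\Delta(N_{t'}\cap K,N_t\cap K)=0$, so (\ref{eq:modulus})
shows that $h(G_t)$ is continuous in $t$. Its values at the endpoints are $2k-2$ and $0$.
\end{proof}

\section{The range of Gurevi\v{c} pressure}\label{sec:pressure}

We work under the hypotheses of Theorem \ref{th:pressure} and write $P(N)=\PG(\vp,T_{\psi_N})$. The
weights $f_n$ of (\ref{eq:fn}) satisfy $f_{n+m}\le f_n*f_m$, and they lie in $\ell^1(\Gamma)$
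because $\vp$ is summable. The relation between pressure and operator norms is familiar from
\cite{Stadlbauer} and \cite{Jaerisch}. What we need is uniformity in the quotient.

\begin{lemma}\label{lem:pressure}
As $n\to\infty$, $\frac1n\log\|f_n\|_N$ converges to $P(N)$, uniformly over $N\lhd\Gamma$.
\end{lemma}

\begin{proof}
We have $Z_n(N)\le f_n(N)\le\|f_n\|_N$, and the last sequence is submultiplicative. Hence
\begin{equation}\label{eq:upper}
P(N)\le\tfrac1n\log\|f_n\|_N\qquad\text{for all }n\ge1.
\end{equation}
Transitivity of $T_\psi$ gives $P(\{e\})>-\infty$, and $P(\{e\})\le P(N)\le\log\|f_1\|_1$. So
$|P(N)|$ is bounded uniformly in $N$.

Let $\mathcal B$ be the finite set given by BIP. By transitivity of $T_\psi$, for each
$b\in\mathcal B$ there are allowed words $u_b$ and $v_b$, with $\psi(u_b)=\psi(v_b)=e$, such that
$u_b$ begins with $z$ and ends with $b$, while $v_b$ begins with $b$ and can be followed by $z$. Let
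$L$ be twice the greatest length of these words. For each $w\in\W_n$, choose $b,b'\in\mathcal B$
such that $bwb'$ is allowed and put $\hat w=u_bwv_{b'}$.

Given $w^{(1)},\ldots,w^{(k)}\in\W_n$, repeating the word $\hat w^{(1)}\cdots\hat w^{(k)}$ gives a
point $x\in[z]$ with $\sigma^jx=x$, where $kn\le j\le k(n+L)$, and
\[
\psi(x_1\cdots x_j)=\psi(w^{(1)})\cdots\psi(w^{(k)}).
\]
By (\ref{eq:distortion}), $\vp^j(x)\ge\sum_i\vp_+(w^{(i)})-Ck$, with $C$ independent of $n$ and $k$.
The pair $(j,x)$, together with the $2k$ chosen elements of $\mathcal B$, determines the words
$w^{(i)}$. Therefore
\[
f_n^{*k}(N)\le\bigl(e^C|\mathcal B|^2\bigr)^k\sum_{j=kn}^{k(n+L)}Z_j(N).
\]
It follows that $\limsup_kf_n^{*k}(N)^{1/k}\le C'e^{nP(N)}$, with $C'$ independent of $n$ and $N$.
Symmetry gives $f_n*\check f_n\le D_nf_n^{*2}$, so (\ref{eq:kesten}) yields
\[
\|f_n\|_N\le C'D_n^{1/2}e^{nP(N)}.
\]
Together with (\ref{eq:upper}), this proves the lemma.
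\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pressure}]
By Theorem \ref{th:chain} and Lemma \ref{lem:pressure}, $t\mapsto P(N_t)$ is a uniform limit of
continuous functions, and so is continuous. Its values at $0$ and $1$ are $\PG(\vp,T_\psi)$ and
$\PG(\vp,\sigma)$. So every value in between is attained, and (\ref{eq:range}) excludes all others.
\end{proof}

\section{Critical exponents and the Laplacian}\label{sec:geometry}

Let $\Gamma$ act on a space $X$ as in Theorem \ref{th:classical}(ii); then $X$ is Gromov hyperbolic.
Fix $o\in X$ and, in this section, write $|g|=d(o,go)$ and $B_n=\{g\in\Gamma:|g|\le n\}$. The
\emph{critical exponent} of $N\lhd\Gamma$ is
\[
\delta(N)=\limsup_{n\to\infty}\frac1n\log\#(N\cap B_n),
\]
and $\delta=\delta(\Gamma)$. We use two known facts. First, $\#B_n\le Ce^{\delta n}$
\cite{Coornaert}. Second, $\delta(N)>\delta/2$ for every infinite normal subgroup $N$
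\cite{ArzhantsevaCashen}. The following is a uniform version of a formula of Coulon, Dal'Bo and
Sambusetti \cite{CDS}.

\begin{lemma}\label{lem:growth}
As $n\to\infty$, $\frac1n\log\|\one_{B_n}\|_N$ converges to
$\delta^*(N):=\max\{\delta(N),\delta/2\}$, uniformly over $N\lhd\Gamma$.
\end{lemma}

\begin{proof}
Choose an integer $D$ such that every point of $X$ is within $D/2$ of $\Gamma o$. Dividing a
geodesic into $k$ equal parts shows that $\one_{B_{kn}}\le\one_{B_{n+D}}^{*k}$. Hence
$\#(N\cap B_{kn})\le\|\one_{B_{n+D}}\|_N^k$, and so $\|\one_{B_{n+D}}\|_N\ge e^{n\delta(N)}$. For
$N=\Gamma$, this says that $\#B_{n+D}\ge e^{n\delta}$. Since
$\|\one_{B_{n+D}}\|_N\ge\|\one_{B_{n+D}}\|_{\{e\}}\ge(\#B_{n+D})^{1/2}$, we conclude that
\[
\|\one_{B_{n+D}}\|_N\ge e^{n\delta^*(N)}.
\]

For the upper bound, let $\delta/2\le s\le\delta+1$ and put $\Phi_s(g)=e^{-s|g|}$. Fix $g\in\Gamma$
and write $(x\cdot g)=\frac12(|x|+|g|-|x^{-1}g|)$. Sort the elements $x\in B_n$ according to
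$i=\lfloor|x|\rfloor$ and $j=\lfloor(x\cdot g)\rfloor$, so that $0\le j\le i\le n$. By
hyperbolicity, $xo$ lies within $i-j+O(1)$ of the point at distance $j$ along a geodesic from $o$ to
$go$. So there are $O(e^{\delta(i-j)})$ elements for each pair $(i,j)$. Each satisfies
$|x^{-1}g|\ge|g|+i-2j-2$. Using $\delta-s\le s$, we obtain
\[
(\one_{B_n}*\Phi_s)(g)\le C\,\Phi_s(g)\sum_{0\le j\le i\le n}e^{(\delta-s)(i-j)+sj}
\le C(n+1)^2e^{sn}\Phi_s(g),
\]
with $C$ independent of $g$, $n$ and $s$. Since $\Phi_s\ge\one_{\{e\}}$, iterating gives
\[
\one_{B_n}^{*k}(N)\le\bigl(C(n+1)^2e^{sn}\bigr)^k\sum_{g\in N}\Phi_s(g).
\]
The last sum is finite for $s>\delta(N)$, and $B_n$ is symmetric. Applying (\ref{eq:kesten}) and
letting $s\downarrow\delta^*(N)$, we get $\|\one_{B_n}\|_N\le C(n+1)^2e^{n\delta^*(N)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:classical}(ii)]
By Theorem \ref{th:chain} and Lemma \ref{lem:growth}, $\delta^*(N_t)$ varies continuously from
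$\delta/2$ to $\delta$. So each number in $(\delta/2,\delta]$ equals $\delta(N_t)$ for some $t$, and
this $N_t$ is infinite. The bound $\delta(N)>\delta/2$ excludes all other values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:classical}(iii)]
Let $\Gamma=\pi_1(M)$ and $M_N=N\backslash\widetilde M$. Let $\mathcal F\subset\widetilde M$ be a
bounded Borel fundamental domain and let $k_n$ be the heat kernel of $\widetilde M$ at time $n$. Put
\[
\eta_n(g)=\sup_{x,y\in\mathcal F}k_n(x,gy).
\]
The Ricci curvature of $\widetilde M$ is bounded below, so the Li--Yau Harnack inequality
\cite{LiYau} applies: positive solutions of the heat equation satisfy $u(x,n)\le Cu(x',n+\frac12)$
whenever $n\ge1$ and $d(x,x')\le\operatorname{diam}\mathcal F$. Using this in each variable,
\[
k_n(x,gy)\le\eta_n(g)\le C^2k_{n+1}(x,gy)\qquad\text{for all }x,y\in\mathcal F.
\]
Integrating over $y$ and summing over $g$ shows that $\eta_n\in\ell^1(\Gamma)$.

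Identify $L^2(M_N)$ with $\ell^2(\Gamma/N)\otimes L^2(\mathcal F)$. The heat operator at time $n$
has norm $e^{-n\lambda_0(M_N)}$ and is given by
\[
u\mapsto\Bigl((\gamma,x)\mapsto\sum_{g\in\Gamma}\int_{\mathcal F}k_n(x,gy)\,u(\gamma g,y)\,dy\Bigr).
\]
Replacing $k_n(x,gy)$ by $\eta_n(g)$ gives an operator of norm $\vol(M)\|\eta_n\|_N$. Comparing
these non-negative kernels,
\[
e^{-n\lambda_0(M_N)}\le\vol(M)\|\eta_n\|_N\le C^2e^{-n\lambda_0(M_N)}.
\]
So $-\frac1n\log\|\eta_n\|_N$ converges to $\lambda_0(M_N)$, uniformly in $N$. By Lemma
\ref{lem:lift}, $\lambda_0(M_N)$ always lies between $\lambda_0(M)=0$ and
$\lambda_0(\widetilde M)$. By Theorem \ref{th:chain}, $\lambda_0(M_{N_t})$ is continuous in $t$, and
so takes every value in this interval. The last statement follows from
$\lambda_0(\mathbb H^d)=(d-1)^2/4$.
\end{proof}

\end{document}
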